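\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{frem}{Further remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\supp}{supp}

\title{A short proof of the sharp bilinear cone restriction estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

This paper gives a proof of Wolff's bilinear restriction theorem for the light
cone which uses only stationary phase, Plancherel's theorem and the
Cauchy--Schwarz inequality.

Let $d\geq3$, and let $\sigma$ be surface measure on
$\Gamma=\{(\xi,|\xi|):\xi\in\R^{d-1},\ 1\leq|\xi|\leq2\}$. Given disjoint closed
sets $\Omega_1,\Omega_2\subset S^{d-2}$, put
\[
\Gamma_i=\{(\xi,|\xi|)\in\Gamma:\xi/|\xi|\in\Omega_i\}.
\]
In the two theorems below, $f,g\in L^2(\sigma)$ are supported in $\Gamma_1$ and
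$\Gamma_2$ respectively.

\begin{theorem}[Wolff \cite{W}]\label{t1}
For every $p>1+\frac2d$,
\begin{equation}\label{main}
\|\widehat{fd\sigma}\,\widehat{gd\sigma}\|_{L^p(\R^d)}
\leq C_{p,\Gamma_1,\Gamma_2}\|f\|_2\|g\|_2 .
\end{equation}
\end{theorem}

The first exponents below $2$ for $d=3$ were obtained by Bourgain \cite{B} and
by Tao and Vargas \cite{TV}. Wolff's proof of the full range combines a wave
packet decomposition, an incidence lemma for light rays, a square function
estimate, an induction on scales and an $\varepsilon$-removal lemma. Tao
\cite{T1} reached the endpoint $p=1+\frac2d$, below which \eqref{main} is false,
and replaced the incidence lemma by an energy estimate on cones. Later treatments
of wider classes of surfaces include \cite{T2}, \cite{C} and the recent paper of
Temur \cite{Te}, which uses polynomial partitioning. All the proofs known to us
rely on wave packets and on an induction on scales.

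The proof given here needs neither. It has no pigeonholing and no loss of
$R^\varepsilon$, and it resembles the proof of the Tomas--Stein theorem. We test
the product of the two waves against a function $h$ and regard the result as the
bilinear form of an operator $T_h$ on $L^2$. We then cut $h$ into time slabs of
a single thickness $\lambda$. Each slab is controlled by conservation of energy,
and separated slabs give almost orthogonal operators. The outcome is
\begin{equation}\label{goal}
\int_{\R^d}|h\,\widehat{fd\sigma}\,\widehat{gd\sigma}|
\lesssim\big(\lambda\|h\|_\infty+\lambda^{-\frac{d-2}4}\|h\|_2\big)
\|f\|_2\|g\|_2\qquad\text{for all }\lambda>0,
\end{equation}
and Theorem \ref{t1} follows on choosing $\lambda$. The same lemmas give Tao's
endpoint theorem, in a stronger form which we have not seen in the literature.

\begin{theorem}\label{t2}
If $p=1+\frac2d$, then \eqref{main} holds, even with the norm of the Lorentz
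space $L^{p,1}(\R^d)$ on the left side.
\end{theorem}

Section 1 recalls the decay of the wave kernel, and Section 2 proves the energy
estimate on cones. The almost orthogonality argument is in Section 3, and
Theorem \ref{t1} is deduced in Section 4. Section 5, which is not needed for
Theorem \ref{t1}, contains the proof of Theorem \ref{t2} and two remarks.

Several ingredients come from earlier work. Lemma \ref{flux} is a form of Tao's
energy estimate \cite[\S13]{T1}, and the transversality behind it is that of
\cite[Lemma 1.3]{W}. The two powers of $\lambda$ in \eqref{goal} are the ones
which are balanced in \cite{W} and \cite{T1}. Splitting a $TT^*$ kernel
according to distance goes back to Tomas \cite{To}, and optimizing the splitting
to get a weak type bound to Bourgain \cite{B0}. Linear $TT^*$ arguments with
pieces separated in time appear in work on bilinear wave estimates in \cite{KRT}
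and \cite{T3}, and restriction estimates are recast as bounds for weighted
operators in \cite{FS}. The last step of Lemma \ref{mainlemma} is the duality
argument familiar from the large sieve; see \cite{Bo}. What appears to be new is
the exchange of factors in Lemma \ref{basic} and its use, for both $T_h$ and
$T_h^*$, in Lemma \ref{mainlemma}.

\medbreak\noindent\emph{List of notation.}

$z=(x,t)$, $z'=(x',t')$: points of $\R^{d-1}\times\R$.

$\gamma$: the exponent $\frac{d-2}2$.

$|A|$, $\chi_A$: Lebesgue measure and indicator function of $A$.

$\|T\|$: operator norm on $L^2(\R^{d-1})$.

$X\lesssim Y$: $X\leq CY$, where $C$ depends only on $d$, $\Omega_1$, $\Omega_2$.

\section{A property of the wave kernel}

Choose disjoint closed sets $U_1,U_2\subset S^{d-2}$ and real smooth functions
$\alpha_i$ on $S^{d-2}$, equal to $1$ on $\Omega_i$ and supported in the
interior of $U_i$. Choose a real $\beta\in C_0^\infty(0,\infty)$ equal to $1$ on
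$[1,2]$, and let $a_i(\xi)=\beta(|\xi|)\alpha_i(\xi/|\xi|)$. For
$f\in L^2(\R^{d-1})$ define
\[
E_if(x,t)=\int e^{i(x\cdot\xi-t|\xi|)}a_i(\xi)f(\xi)\,d\xi .
\]
If $f$ is supported in $\Gamma_i$ and is regarded as a function of $\xi$, then
$\widehat{fd\sigma}(x,t)=\sqrt2\,E_if(-2\pi x,2\pi t)$. So it is enough to
estimate $E_1f\,E_2g$ for arbitrary $f,g\in L^2(\R^{d-1})$. The hypotheses are
symmetric, and everything we prove remains true with the indices $1$ and $2$
exchanged.

By the Cauchy--Schwarz inequality and Plancherel's theorem,
\begin{equation}\label{energy}
\|E_if\|_\infty+\sup_t\|E_if(\cdot,t)\|_2\lesssim\|f\|_2 .
\end{equation}
The operator $E_iE_i^*$ is convolution with
\[
K_i(x,t)=\int e^{i(x\cdot\xi-t|\xi|)}a_i(\xi)^2\,d\xi ,
\]
and $|K_i|$ is even. The following bounds are classical. A \emph{cone} means a
set invariant under positive dilations.

\begin{lemma}\label{kernel}
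{\rm 1.} For $t\geq0$ we have
$|K_i(x,t)|\lesssim(1+t)^{-\gamma}(1+|t-|x||)^{-2}$.

{\rm 2.} Let $V\subset\R^d$ be a closed cone containing none of the vectors
$\pm(\omega,1)$, $\omega\in\supp\alpha_i$. Then
$|K_i(z)|\leq C_{V,N}(1+|z|)^{-N}$ on $V$, for every $N$.
\end{lemma}

\begin{proof}
Stationary phase on the sphere \cite[Theorem 1.2.1]{So} gives, for
$r\in\supp\beta$ and all $x$,
\[
\int_{S^{d-2}}e^{irx\cdot\omega}\alpha_i(\omega)^2\,d\omega
=\sum_\pm e^{\pm ir|x|}b_\pm(r,x),\qquad
|\partial_r^kb_\pm(r,x)|\leq C_k(1+|x|)^{-\gamma}.
\]
Write $K_i$ in polar coordinates and integrate by parts in $r$. For $t\geq0$
this gives $|K_i(x,t)|\leq C_N(1+|x|)^{-\gamma}(1+|t-|x||)^{-N}$. Part 1 follows
because $1+t\leq(1+|x|)(1+|t-|x||)$.

For part 2, the gradient of the phase is $x-t\xi/|\xi|$. It does not vanish for
$z\in V\setminus\{0\}$ and $\xi\in\supp a_i$, so by compactness its length is at
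least $c_V|z|$. Now integrate by parts in $\xi$.
\end{proof}

\section{A lemma of Tao}

Let $S=\{r\omega:r\geq0,\ \omega\in U_1\}\subset\R^{d-1}$. For $t\geq0$ the
kernel $K_1$ is concentrated near the part of the light cone $t=|x|$ lying over
$S$. A wave $E_2g$ crosses this surface transversally, so only a bounded amount
of energy passes through it.

\begin{lemma}\label{flux}
Uniformly in $s\in\R$, we have
$\int_S|E_2g(x,|x|+s)|^2\,dx\lesssim\|g\|_2^2$.
\end{lemma}

\begin{proof}
Let $L g(x)=E_2g(x,|x|+s)$ for $x\in S$. The kernel of $LL^*$ is
$K_2(x-x',|x|-|x'|)$. Consider the closed symmetric cone
\[
V=\Big\{(y,\tau):\min_{\omega\in U_1}|y-\tau\omega|^2\leq|y|^2-\tau^2\Big\}.
\]
If $|\theta|=1$ and $\pm(\theta,1)\in V$, then $\theta\in U_1$. Hence part 2 of
Lemma \ref{kernel} applies to $K_2$ on $V$.

Let $x=r\omega$ and $x'=r'\omega'$ be points of $S$, with
$\omega,\omega'\in U_1$, and let $(y,\tau)=(x-x',r-r')$. Then $(y,\tau)\in V$.
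Indeed, we may assume $r\geq r'$ by symmetry, and then
\[
|y-\tau\omega|^2=r'^2|\omega-\omega'|^2\leq rr'|\omega-\omega'|^2=|y|^2-\tau^2 .
\]
So the kernel of $LL^*$ is $O((1+|x-x'|)^{-d})$, and $LL^*$ is bounded on
$L^2(S)$ by Young's inequality in $\R^{d-1}$.
\end{proof}

We use this in the following form.

\begin{lemma}\label{weighted}
For all $\lambda>0$ and $z'\in\R^d$,
\[
\int_{|t-t'|\geq\lambda}|K_1(z-z')|\,|E_2g(z)|^2\,dz
\lesssim\lambda^{-\gamma}\|g\|_2^2 .
\]
\end{lemma}

\begin{proof}
Translating $E_2g$ multiplies $g$ by a unimodular function, and
$|E_2g(-z)|=|E_2\bar g(z)|$. So we may take $z'=0$ and integrate only over
$t\geq\lambda$. On the region $x\in S$ we substitute $t=|x|+s$. By part 1 of
Lemma \ref{kernel} and Lemma \ref{flux}, its contribution is
\[
\lesssim\lambda^{-\gamma}\int_\R(1+|s|)^{-2}\int_S|E_2g(x,|x|+s)|^2\,dx\,ds
\lesssim\lambda^{-\gamma}\|g\|_2^2 .
\]
Since $\supp\alpha_1$ lies in the interior of $U_1$, part 2 of Lemma
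\ref{kernel} applies to $K_1$ on the closure of $\{x\notin S,\ t\geq0\}$. Thus
$|K_1(z)|\lesssim\lambda^{-\gamma}(1+|z|)^{-d-1}$ on the remaining region, and
there we use $|E_2g|\lesssim\|g\|_2$.
\end{proof}

\section{Main lemma}

From now on $h$ and $h'$ are bounded measurable functions on $\R^d$ with compact
support. Define an operator on $L^2(\R^{d-1})$ by
\[
T_hg=E_1^*(h\,E_2g),\qquad\text{so that}\qquad
\langle T_hg,f\rangle=\int_{\R^d}h\,E_2g\,\overline{E_1f}.
\]
The adjoint $T_h^*f=E_2^*(\bar h\,E_1f)$ has the same form, with the indices
exchanged. If $v=E_2g$ and $v'=E_2g'$, then
\begin{equation}\label{tt}
\langle T_hg,T_{h'}g'\rangle
=\iint K_1(z'-z)\,h(z)v(z)\,\overline{h'(z')v'(z')}\,dz\,dz' .
\end{equation}

\begin{lemma}\label{basic}
Let $\lambda>0$.

{\rm 1.} If $h(x,t)=0$ for $t$ outside a set of measure $\lambda$, then
$\|T_h\|\lesssim\lambda\|h\|_\infty$.

{\rm 2.} With $v=E_2g$ and $v'=E_2g'$,
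\[
\iint_{|t-t'|\geq\lambda}|K_1(z'-z)|\,|h(z)v(z)|\,|h'(z')v'(z')|\,dz\,dz'
\lesssim\lambda^{-\gamma}\|h\|_2\|h'\|_2\|g\|_2\|g'\|_2 .
\]

{\rm 3.} If $|t-t'|\geq\lambda$ whenever $h(z)h'(z')\neq0$, then
\[
\|T_h^*T_{h'}\|+\|T_hT_{h'}^*\|\lesssim\lambda^{-\gamma}\|h\|_2\|h'\|_2 .
\]
\end{lemma}

\begin{proof}
Part 1 holds because $\int|E_1f\,E_2g|\,dx\lesssim\|f\|_2\|g\|_2$ for each $t$,
by \eqref{energy}.

For part 2, pair each test function with the wave at the \emph{other} point. By
the Cauchy--Schwarz inequality, the square of the left side is at most
\[
\iint_{|t-t'|\geq\lambda}|K_1(z'-z)|\,|h(z)|^2|v'(z')|^2\ \cdot
\iint_{|t-t'|\geq\lambda}|K_1(z'-z)|\,|h'(z')|^2|v(z)|^2 .
\]
Apply Lemma \ref{weighted} to the $z'$ integral in the first factor and to the
$z$ integral in the second. The factors are
$\lesssim\lambda^{-\gamma}\|h\|_2^2\|g'\|_2^2$ and
$\lesssim\lambda^{-\gamma}\|h'\|_2^2\|g\|_2^2$ respectively.

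In part 3, the bound for $T_h^*T_{h'}$ follows from \eqref{tt} and part 2.
Exchanging the indices gives the bound for $T_hT_{h'}^*$.
\end{proof}

By a \emph{$\lambda$-slab} we mean one of the sets
$\{j\lambda\leq t<(j+1)\lambda\}$, $j\in\Z$.

\begin{lemma}\label{mainlemma}
Let $\lambda>0$, and let $h_j$ be the restriction of $h$ to the $j$th
$\lambda$-slab. Then
\[
\|T_h\|\lesssim\max_j\|T_{h_j}\|+\lambda^{-\gamma/2}\|h\|_2 .
\]
\end{lemma}

\begin{proof}
By treating even and odd $j$ separately, we may assume that the slabs on which
$h$ is nonzero are at distance at least $\lambda$ from each other. Fix $g$ with
$\|g\|_2=1$ and put
\[
T_j=T_{h_j},\qquad M=\max_j\|T_j\|,\qquad F_j=T_jg,\qquad B=\sum_j\|F_j\|_2^2 .
\]

We first expand $\|\sum_jF_j\|_2^2$. By \eqref{tt}, the terms
$\langle F_j,F_k\rangle$ with $j\neq k$ are integrals of one and the same
function over disjoint subsets of $\{|t-t'|\geq\lambda\}$. A single application
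of part 2 of Lemma \ref{basic}, with $h'=h$ and $g'=g$, therefore bounds their
sum, and
\begin{equation}\label{first}
\|T_hg\|_2^2\leq B+C\lambda^{-\gamma}\|h\|_2^2 .
\end{equation}

Next, $B=\langle g,\sum_jT_j^*F_j\rangle$. Hence, by part 3 of Lemma
\ref{basic},
\begin{align*}
B^2\leq\Big\|\sum_jT_j^*F_j\Big\|_2^2
&\leq\sum_j\|T_j^*F_j\|_2^2
 +\sum_{j\neq k}\|T_kT_j^*\|\,\|F_j\|_2\|F_k\|_2\\
&\leq M^2B+C\lambda^{-\gamma}\Big(\sum_j\|h_j\|_2\|F_j\|_2\Big)^2\\
&\leq\big(M^2+C\lambda^{-\gamma}\|h\|_2^2\big)B .
\end{align*}
Thus $B\leq M^2+C\lambda^{-\gamma}\|h\|_2^2$, and \eqref{first} completes the
proof.
\end{proof}

\section{Proof of Theorem 1}

Lemma \ref{mainlemma} and part 1 of Lemma \ref{basic} give
\[
\|T_h\|\lesssim\lambda\|h\|_\infty+\lambda^{-\frac{d-2}4}\|h\|_2
\]
for every $\lambda>0$, which is \eqref{goal} in operator form. If $h$ vanishes
outside a bounded set $A$ of positive measure, we take
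$\lambda=|A|^{2/(d+2)}$ and obtain
\begin{equation}\label{weak}
\|T_h\|\lesssim\|h\|_\infty|A|^{\frac2{d+2}} .
\end{equation}

Let $\|f\|_2=\|g\|_2=1$ and $w=E_2g\,\overline{E_1f}$. For $s,R>0$, let
$A=\{z:|z|\leq R,\ |w(z)|>s\}$ and $h=\chi_A\,\bar w/|w|$. Then
\[
s|A|\leq\int_A|w|=\langle T_hg,f\rangle\lesssim|A|^{\frac2{d+2}} .
\]
Letting $R\to\infty$, we find that $|\{|w|>s\}|\lesssim s^{-1-2/d}$. Also
$\|w\|_\infty\leq C$ by \eqref{energy}, which settles the case $p=\infty$. For
$1+\frac2d<p<\infty$,
\[
\|E_1f\,E_2g\|_p^p=p\int_0^Cs^{p-1}|\{|w|>s\}|\,ds
\lesssim p\int_0^Cs^{p-2-\frac2d}\,ds .
\]
The last integral is finite, and Theorem \ref{t1} is proved. \qed

\section{Further remarks}

We now turn to the endpoint. Let $q=\frac{d+2}2=\gamma+2$, the exponent dual to
$1+\frac2d$. As in \cite{KT}, the point is to find a gain in the interaction of
different dyadic levels. We use the Cotlar--Stein lemma
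\cite[Chapter VII, \S2]{St} in this form: if finitely many Hilbert space
operators $P_k$, $k\in\Z$, satisfy
$\|P_k^*P_l\|+\|P_kP_l^*\|\leq C2^{-c|k-l|}$ with $c>0$, then $\|\sum_kP_k\|$ is
bounded in terms of $C$ and $c$.

\begin{lemma}\label{levels}
For $k$ in a finite subset of $\Z$, let $A_k$ be a bounded set with
$|A_k|\leq2^{kq}$, and let $|h^{(k)}|\leq2^{-k}\chi_{A_k}$. Then
$\|\sum_kT_{h^{(k)}}\|\lesssim1$.
\end{lemma}

\begin{proof}
Let $P_k=T_{h^{(k)}}$. By \eqref{weak}, any function $h$ with
$|h|\leq2^{-k}\chi_{A_k}$ satisfies
\begin{equation}\label{piece}
\|T_h\|\lesssim1,\qquad\|h\|_2\leq2^{k\gamma/2}.
\end{equation}
Fix $k\leq l$, write $l=k+8m$ with $m\geq0$ real, and let $\lambda=2^{k+6m}$.
Call a $\lambda$-slab \emph{heavy} if it meets $A_k$ in measure greater than
$2^{kq-m}$. There are at most $2^m$ heavy slabs. Write
\[
h^{(k)}=\phi+\phi',\qquad h^{(l)}=\psi+\psi',
\]
where $\phi'$ is the restriction of $h^{(k)}$ to the heavy slabs, and $\psi'$ is
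the restriction of $h^{(l)}$ to the heavy slabs and their neighbors. Then
\begin{align*}
\|T_\phi\|&\lesssim2^{-k}(2^{kq-m})^{1/q}+\lambda^{-\gamma/2}2^{k\gamma/2}
 =2^{-m/q}+2^{-3\gamma m},\\
\|T_{\psi'}\|&\lesssim2^m\lambda2^{-l}=2^{-m},\\
\|T_{\phi'}^*T_\psi\|+\|T_{\phi'}T_\psi^*\|
 &\lesssim\lambda^{-\gamma}2^{(k+l)\gamma/2}=2^{-2\gamma m}.
\end{align*}
The first line follows from Lemma \ref{mainlemma}, with \eqref{weak} applied on
each slab. The second and third follow from parts 1 and 3 of Lemma \ref{basic}.
Since $2\gamma\geq1>1/q$, all three bounds are $\lesssim2^{-m/q}$. Now
\[
P_k^*P_l=T_\phi^*P_l+T_{\phi'}^*T_{\psi'}+T_{\phi'}^*T_\psi ,
\]
and $P_kP_l^*$ has the analogous expansion. By \eqref{piece}, both have norm
$\lesssim2^{-m/q}=2^{-|k-l|/(8q)}$. The case $k>l$ follows by taking adjoints,
and the Cotlar--Stein lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
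Let $p=1+\frac2d$, and let $f$, $g$, $w$ be as in Section 4. Let $w_R^*$ be the
decreasing rearrangement of $|w|\chi_{\{|z|\leq R\}}$. For each $k$ with
$w_R^*(2^{kq})>0$, choose $A_k\subset\{|z|\leq R\}$ of measure $2^{kq}$ on which
$|w|\geq w_R^*(2^{kq})$, and put $h^{(k)}=2^{-k}\chi_{A_k}\bar w/|w|$. For any
finite set of such $k$, Lemma \ref{levels} gives
\[
\sum_k2^{k(q-1)}w_R^*(2^{kq})\leq\sum_k2^{-k}\int_{A_k}|w|
=\Big\langle\sum_kT_{h^{(k)}}g,f\Big\rangle\lesssim1 .
\]
Since $q-1=q/p$, the sum on the left, extended over all $k\in\Z$, is comparable
to $\int_0^\infty s^{1/p}w_R^*(s)\,\frac{ds}s$. Letting $R\to\infty$, we obtain
$\|w\|_{L^{p,1}}\lesssim1$. Finally, $\|w\|_p\lesssim\|w\|_{L^{p,1}}$.
\end{proof}

\begin{frem}
1. The sharp linear restriction theorem for the cone in $\R^4$ is derived from
Theorem \ref{t1} by rescaling in \cite[\S5]{W}, so it too no longer depends on
wave packets. We make no claim about the X-ray estimates in the appendix of
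\cite{W}.

2. Sections 3--5 use nothing about the cone beyond \eqref{energy}, Lemma
\ref{weighted} and their counterparts with the indices exchanged. Lemma
\ref{weighted}, however, depends on the concentration of $K_1$ near a
hypersurface. The corresponding kernel for the paraboloid fills a solid cone,
and the argument as written does not give the theorem of \cite{T2}.
\end{frem}

\end{document}
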